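\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\hdim}{dim_H}
\DeclareMathOperator{\pdim}{dim_P}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Sharp distance set bounds for regular sets]{Sharp distance set bounds for sets of equal Hausdorff and packing dimension}
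\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\R^d$ have Hausdorff and packing dimension $s$. For all $d\ge2$ and $0<t\le s$, we determine the optimal lower bound for the dimension of the distance sets of $X$ pinned in a set of Hausdorff dimension $t$. This extends the theorem of Shmerkin and Wang for $s=d/2$ to every $s$, and gives the sharp size of the exceptional set of pins for $s\ge d/2$. In even ambient dimension, the least possible dimension of the distance set of $X$, pinned or not, is $s-d/2+1$ for $d/2-1\le s\le d/2$. In odd ambient dimension, the pinned bound jumps from $0$ to at least $1/2$ at $s=(d-1)/2$. In every dimension, the threshold $d/2$ for full dimension is optimal within this class of sets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Distance sets of regular sets}

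For $X\subset\R^d$ and $y\in\R^d$, write $\Delta^y(x)=|x-y|$ and $\Delta(X)=\bigcup_{y\in X}\Delta^y(X)$. Falconer \cite{Falconer85} asked how large $\Delta(X)$ must be in terms of $\hdim X$. A recent preprint of OpenAI \cite{OpenAI} (see also \cite{BIY}) shows that $\Delta(X)$ has positive length when $\hdim X>d/2$. That theorem does not address the pinned distance sets $\Delta^y(X)$, nor sets of dimension below $d/2$.

For general Borel sets of dimension $s\le d/2$, explicit pinned bounds were obtained by Shmerkin and Wang \cite{SW} and by Du, Ou, Ren and Zhang \cite{DORZ}. The latter bound is $\frac{2d+1}{d+1}s-(d-1)$. Further progress, below or just above $d/2$, is due to Fiedler and Stull \cite{FS} and Iosevich and Yavicoli \cite{IY} for $d=2$, and to Cs\"ornyei and Stull \cite{CS} for $d=3,4$.

Call a Borel set \emph{$s$-regular} if $\hdim X=\pdim X=s$. This is much weaker than Ahlfors regularity. Following planar work of Orponen \cite{Orponen17} and Shmerkin \cite{Shmerkin19}, Shmerkin and Wang \cite[Theorem 1.4]{SW} proved that every $(d/2)$-regular set $X\subset\R^d$ satisfies
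\begin{equation}\label{eq:SW}
\hdim\{y\in X:\hdim\Delta^y(X)<1-\eta\}<d/2\qquad(\eta>0).
\end{equation}
In the plane they also obtained $\sup_{y\in X}\hdim\Delta^y(X)=s$ for $s\le 1$. For $d\ge3$ their argument uses an $L^2$ projection estimate, whose exponent below the threshold is $2s+1-d$.

We give the optimal form of this theorem, for every $s$ and for arbitrary sets of pins of dimension at most $s$.

\subsubsection{The sharp bound for arbitrary pins}

For $s,t>0$, let
\begin{equation}\label{eq:Phi}
\Phi_d(s,t)=\max\Big\{0,\ \min\Big\{1,\ s+\lceil t\rceil+1-d,\ \frac{s+t+2-d}{2}\Big\}\Big\}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $0<t\le s\le d$, and let $X\subset\R^d$ be $s$-regular. For every $u<\Phi_d(s,t)$,
\[
\hdim\{y\in\R^d:\hdim\Delta^y(X)\le u\}<t.
\]
In particular, every $Y\subset\R^d$ with $\hdim Y\ge t$ satisfies
\[
\sup_{y\in Y}\hdim\Delta^y(X)\ge\Phi_d(s,t).
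\]
\end{theorem}

No regularity is required of $Y$, and no non-concentration near planes is required of either set. Since $\Phi_d(d/2,d/2)=1$, the theorem contains \eqref{eq:SW}. It cannot be improved for any value of the parameters.

\begin{theorem}\label{thm:sharp}
For all $d\ge 2$ and $0<t\le s\le d$, there are a compact $s$-regular set $X\subset\R^d$ and a compact set $Y\subset\R^d$ with $\hdim Y=t$ such that $\hdim\Delta^y(X)\le\Phi_d(s,t)$ for all $y\in Y$.
\end{theorem}

For $s\ge d/2$, these two results solve the exceptional set problem for regular sets at every level $u$.

\begin{corollary}\label{cor:exc}
Let $X\subset\R^d$ be $s$-regular with $s\ge d/2$, and let $0<u\le1$. Then
\[
\hdim\{y\in\R^d:\hdim\Delta^y(X)<u\}\le\max\{0,\ d-s-2+2u,\ \lceil d-s+u\rceil-2\}.
\]
No smaller bound holds for all such $X$.
\end{corollary}

For example, when $\eta\le1/4$ the dimension in \eqref{eq:SW} is at most $d/2-2\eta$, even if $y$ ranges over all of $\R^d$.

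\subsubsection{Pins in the set itself}

One might expect a better bound when $Y=X$, or for the unpinned distance set. In even dimensions there is none.

\begin{theorem}\label{thm:even}
Let $d$ be even and $0<s<d/2$, and put $\theta=\max\{0,s-d/2+1\}$.
\begin{enumerate}[(i)]
\item Every $s$-regular $X\subset\R^d$ satisfies $\sup_{y\in X}\hdim\Delta^y(X)\ge\theta$.
\item There is a compact $s$-regular $X\subset\R^d$ with $\hdim\Delta(X)=\theta$.
\item For every $\e>0$ there is a compact Ahlfors $s$-regular $X\subset\R^d$ with $\hdim\Delta(X)\le\theta+\e$. If $s<d/2-1$, one can have $\hdim\Delta(X)=0$.
\end{enumerate}
\end{theorem}

Thus in $\R^4$ the optimal bound is $s-1$ for $1\le s\le2$. Moreover, $\R^4$ contains Ahlfors regular sets of any dimension $s<1$ whose distance sets have dimension zero. In odd dimensions the answer is discontinuous.

\begin{theorem}\label{thm:odd}
Let $d\ge3$ be odd.
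\begin{enumerate}[(i)]
\item If $(d-1)/2<s\le d/2$, every $s$-regular $X\subset\R^d$ satisfies
\[
\sup_{y\in X}\hdim\Delta^y(X)\ge s-d/2+1>1/2.
\]
\item If $0<s\le(d-1)/2$, there is a compact $s$-regular $X\subset\R^d$ with $\hdim\Delta^y(X)=0$ for all $y\in X$. It can be taken Ahlfors regular if $s<(d-1)/2$.
\end{enumerate}
\end{theorem}

Falconer's lattice examples, which show that $d/2$ is the right threshold for general sets, are far from regular. Nevertheless, regularity does not lower the threshold in any dimension.

\begin{theorem}\label{thm:threshold}
For $d\ge2$ and $0<s<d/2$, there is a compact $s$-regular $X\subset\R^d$ with
\[
\hdim\Delta(X)\le1-\big(1-\sqrt{2s/d}\,\big)^2<1.
\]
\end{theorem}

The regularity assumption in Theorem \ref{thm:main} can be weakened (Theorem \ref{thm:sparse}), but we have not been able to remove it. Also, for odd $d$ and $(d-1)/2<s<d/2$, we do not determine the optimal bound when $Y=X$.

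\subsection{Methods}

The proof of Theorem \ref{thm:main} follows the scheme of \cite{SW}, which builds on \cite{HS,Orponen17,KS}. On a small cube around $x$, the map $\Delta^y$ is close to the orthogonal projection in the direction of $x-y$. One therefore needs many such directions, and a projection theorem that can exploit them.

The directions come from Ren's radial projection theorem \cite{Ren}, with direct arguments for measures that charge a plane. The projection theorem is deduced from the Furstenberg set estimate of Ren and Wang \cite{RW}, by induction on $d$. This induction was introduced for Hausdorff dimension by Cholak, Cs\"ornyei, Lutz, Lutz, Mayordomo and Stull \cite{CCLLMS}. It was discretized in \cite{CS} for direction sets of dimension greater than $d-2$. We need direction sets of every dimension, and give a short proof based on energies.

The examples for Theorems \ref{thm:sharp} and \ref{thm:threshold} are defined by restricting binary digits. They are related to the arithmetic examples for projections of Kaufman and Mattila \cite{KM}, and to the single-scale almost regular example of Orponen and Ren \cite{OR}. The difficulty is that the period of the digit pattern must tend to infinity while the set stays regular.

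The examples in Theorems \ref{thm:even} and \ref{thm:odd} start from Lenz's observation (see \cite{Erdos}) that concentric spheres in orthogonal subspaces determine a single distance. We make all pairs of separated pieces of one Cantor set imitate this configuration, each pair in its own range of scales. This suffices because covers for Hausdorff dimension may mix scales.

\subsection{Organization of the paper}

Section \ref{sec:prelim} states the two external results we rely on. Section \ref{sec:proj} proves the projection theorem, and Section \ref{sec:dist} the lower bounds for distance sets. The examples occupy Sections \ref{sec:digits} and \ref{sec:spheres}. Section \ref{sec:ext} contains an extension and the remaining questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on the fixed exponents and measures but not on the scale. The closed unit ball of $\R^d$ is $B^d$, and $B_\rho$ is any ball of radius $\rho$. The least number of sets of diameter at most $r$ needed to cover $A$ is $|A|_r$. The half-open dyadic cubes of side $2^{-a}$ form $\cD_a$, and $\cD_a(x)$ is the one containing $x$. Hausdorff content is denoted by $\cH^\beta_\infty$.

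The normalized restriction of $\mu$ to $A$ is $\mu_A$. A \emph{$t$-Frostman measure} is a compactly supported probability measure with $\mu(B_\rho)\lesssim\rho^t$. We put $\pi(x,y)=(x-y)/|x-y|$, and measure the distance between unit vectors by $|e\wedge e'|$, the sine of their angle. Standard facts on dimension can be found in \cite{Mattila}.

\subsection{The Furstenberg set estimate}

Let $r\in2^{-\N}$. A family $\cP$ of dyadic $r$-cubes is an \emph{$(r,s,C)$-set} if, for $r\le\rho\le1$, every $B_\rho$ meets at most $C\rho^s|\cP|$ of them. A \emph{dyadic $r$-tube} is the union of the lines $x_2=ax_1+b$, with $(a,b)$ in a dyadic $r$-square of $[-1,1)\times\R$. We identify the tube with this square.

\begin{theorem}[Ren--Wang {\cite[Theorem 4.1]{RW}}]\label{thm:RW}
Given $s\in(0,2]$, $t\in(0,1]$ and $\zeta>0$, there is $\eta>0$ such that the following holds for small $r$. Let $\cP$ be a nonempty $(r,s,r^{-\eta})$-set of squares in $[0,1)^2$. For each $Q\in\cP$, let $\cT(Q)$ be an $(r,t,r^{-\eta})$-set of $M$ dyadic tubes meeting $Q$. Then
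\[
\Big|\bigcup_{Q\in\cP}\cT(Q)\Big|\gtrsim r^{-\min\{s,(s+t)/2,1\}+\zeta}M.
\]
\end{theorem}

\subsection{Thin tubes}

We use a qualitative form of a notion from \cite{SW,OSW}.

\begin{definition}
Let $\mu,\nu$ be probability measures with disjoint compact supports. The pair $(\mu,\nu)$ has \emph{$\sigma$-thin tubes} if there is a Borel set $G\subset\supp\mu\times\supp\nu$ with $(\mu\times\nu)(G)>0$ such that
\begin{equation}\label{eq:thin}
\nu\{y:(x,y)\in G,\ |\pi(x,y)\wedge e|\le\rho\}\lesssim\rho^\sigma
\end{equation}
uniformly in $x$, $e\in S^{d-1}$ and $\rho>0$.
\end{definition}

\begin{theorem}[Ren]\label{thm:Ren}
Let $1\le k\le d-1$ be an integer and $k-1<\sigma<t\le k$. Let $\mu,\nu$ be $t$-Frostman measures on $\R^d$ with disjoint supports, both vanishing on all affine $k$-planes. Then $(\mu,\nu)$ has $\sigma$-thin tubes.
\end{theorem}

This is a special case of \cite[Theorem 1.13]{Ren}; the planar case is in \cite{OSW}. Ren's statement gives \eqref{eq:thin} after removing two sets of pairs. One has measure $O(K^{-\eta})$, where $K$ is a large parameter. The other consists of the pairs lying in an $r_0$-neighborhood of a $k$-plane that has mass at least $K^{-1}$. Fix $K$ large. By compactness, the second set is empty once $r_0$ is small.

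\section{A quantitative projection theorem}\label{sec:proj}

\subsection{Admissible exponents}

Throughout this section $r\in2^{-\N}$. Let $(I,p)$ and $(J,q)$ be probability spaces, and let $i\mapsto x_i\in B^d$ and $j\mapsto e_j\in S^{d-1}$ be measurable. The \emph{$s$-energy} of the points and the \emph{$t$-energy} of the directions are
\[
\iint\max\{|x_i-x_{i'}|,r\}^{-s}\,dp\,dp,\qquad
\iint\max\{|e_j\wedge e_{j'}|,r\}^{-t}\,dq\,dq.
\]

\begin{definition}\label{def:adm}
Let $s,t>0$ and $0<u\le 1$. The tuple $(d,s,t,u)$ is \emph{admissible} if there is $\e>0$ such that the following holds for all small $r$. Whenever both energies are at most $r^{-\e}$ and $G\subset I\times J$ satisfies $(p\times q)(G)\ge r^\e$, there is $j\in J$ with
\begin{equation}\label{eq:adm}
\big|\{e_j\cdot x_i:(i,j)\in G\}\big|_r\ge r^{-u}.
\end{equation}
\end{definition}

Admissibility is preserved when $s$ or $t$ increases, or $u$ decreases.

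\begin{theorem}\label{thm:proj}
If $d\ge2$, $0<s\le d$, $0<t\le d-1$ and $0<u<\Phi_d(s,t)$, then $(d,s,t,u)$ is admissible.
\end{theorem}

\subsection{The planar case}

\begin{lemma}\label{lem:plane}
Theorem \ref{thm:proj} holds for $d=2$.
\end{lemma}

\begin{proof}
Here $\Phi_2(s,t)=\min\{s,(s+t)/2,1\}$. Let $\e$ be small, and suppose that the hypotheses of Definition \ref{def:adm} hold but \eqref{eq:adm} fails for all $j$.

Discard those $i$ for which $\int\max\{|x_i-x_{i'}|,r\}^{-s}dp(i')>r^{-3\e}$, and likewise for $j$. By Markov's inequality this removes mass at most $2r^{2\e}$ from $G$. For $\rho\ge r$, the remaining points in any $\rho$-ball have mass $\lesssim r^{-3\e}\rho^s$, and the remaining directions in any $\rho$-arc have mass $\lesssim r^{-3\e}\rho^t$. Rotating by $\pi/2$ if needed and losing at most half of $G$, we may assume that each $e_j^\perp$ has slope in $[-1,1)$. A fixed homothety places the points in $[0,1)^2$.

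Give each dyadic $r$-square $Q$ the mass $p(Q)$ of the remaining points in it. Similarly, give each dyadic $r$-interval of slopes $\theta$ a mass $q(\theta)$. If $q(\theta)>0$, choose $j(\theta)$ with slope in $\theta$ whose fiber in $G$ has at least the average mass for that interval. Let $\cP_\theta$ consist of the squares containing some $x_i$ with $(i,j(\theta))\in G$. Then
\[
\sum_\theta\sum_{Q\in\cP_\theta}p(Q)q(\theta)\gtrsim r^\e.
\]
Masses below $r^3$ contribute $O(r)$ to this sum. Dyadic pigeonholing therefore gives families $\cP$ and $\Theta$, on each of which the masses are constant up to a factor $2$, that contribute at least $r^{2\e}$. It follows that $\cP$ is an $(r,s,O(r^{-5\e}))$-set and $\Theta$ is an $(r,t,O(r^{-5\e}))$-set. It also follows that $Q\in\cP_\theta$ for $\gtrsim r^{2\e}|\cP||\Theta|$ pairs $(Q,\theta)\in\cP\times\Theta$.

Hence there are an integer $M\gtrsim r^{2\e}|\Theta|$ and a family $\cP'\subset\cP$ with $|\cP'|\gtrsim r^{2\e}|\cP|$, such that each $Q\in\cP'$ lies in $\cP_\theta$ for at least $M$ intervals $\theta\in\Theta$. For $M$ of these, pick a dyadic tube with slope interval $\theta$ meeting $Q$, and call the resulting family $\cT(Q)$. The families $\cP'$ and $\cT(Q)$ satisfy the hypotheses of Theorem \ref{thm:RW} with constant $O(r^{-7\e})$.

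Since \eqref{eq:adm} fails for $j(\theta)$, we have used $O(r^{-u})$ tubes for each $\theta$. So
\[
r^{-u}|\Theta|\gtrsim r^{-\Phi_2(s,t)+\zeta+2\e}|\Theta|.
\]
This is false if first $\zeta$ and then $\e$ are chosen small.
\end{proof}

\subsection{Random slices}

Both inductive steps use the following discretized slicing argument.

\begin{lemma}\label{lem:slice}
Let $s>1$ and $\e>0$, and let $D:I\times I\to[r,2]$ satisfy $\iint D^{-s}dp\,dp\le r^{-\e}$. Let $I_\omega\subset I$ be a jointly measurable random set such that, for all $i,i'$,
\[
\PP(i\in I_\omega)=\kappa\gtrsim r,\qquad \PP(i,i'\in I_\omega)\lesssim r^2/D(i,i').
\]
Suppose that $(p\times q)(G)\ge r^\e$, and let $\Omega_0$ be an event with $\PP(\Omega_0)\le r^{6\e}$. If $r$ is small, there is $\omega\notin\Omega_0$ with $p(I_\omega)>0$ such that $p_\omega=p_{I_\omega}$ satisfies
\[
\iint D^{-(s-1)}dp_\omega\,dp_\omega\le r^{-5\e},\qquad (p_\omega\times q)(G)\ge r^\e/2.
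\]
\end{lemma}

\begin{proof}
Write $m=p(I_\omega)$ and $E=\iint D^{-(s-1)}dp_\omega dp_\omega\gtrsim1$. By Fubini,
\[
\int m^2\,d\PP\lesssim\int m^2E\,d\PP\lesssim r^{2-\e}.
\]
Under the probability measure $d\widetilde\PP=\kappa^{-1}m\,d\PP$, the mean of $(p_\omega\times q)(G)$ is $(p\times q)(G)\ge r^\e$. Each of the events
\[
\{m<r^{1+2\e}\},\qquad\{mE>r^{1-3\e}\},\qquad\Omega_0
\]
has $\widetilde\PP$-probability $O(r^{2\e})$. This is immediate for the first, and follows from Markov's inequality for the second and Cauchy--Schwarz for the third. So some $\omega$ outside all three has $(p_\omega\times q)(G)\ge r^\e/2$. For this $\omega$, $E\le r^{-5\e}$.
\end{proof}

\begin{lemma}\label{lem:induct}
Let $d\ge3$ and $0<u'<u$. The tuple $(d,s,t,u')$ is admissible in each of these cases:
\begin{enumerate}[(a)]
\item $s>1$, $t<d-2$, and $(d-1,s-1,t,u)$ is admissible;
\item $t>1$, $s<d-1$, and $(d-1,s,t-1,u)$ is admissible.
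\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\e<(u-u')/6$ so small that $8\e$ works in Definition \ref{def:adm} for the tuple in dimension $d-1$. Consider points, directions and a set $G$ in dimension $d$ satisfying the hypotheses of that definition with $\e$. Let $n$ be uniform on $S^{d-1}$ and let $P$ be the orthogonal projection onto $n^\perp$. Put $x_i'=Px_i$ and $e_j'=Pe_j/|Pe_j|$, with an arbitrary choice if $Pe_j=0$.

(a) We slice the points. Let $a$ be uniform on $[-2,2]$ and independent of $n$. Set $\omega=(n,a)$ and $I_\omega=\{i:|x_i\cdot n-a|<r\}$. Since $\PP(|z\cdot n|<2r)\lesssim r/\max\{|z|,r\}$, Lemma \ref{lem:slice} applies with $\kappa=r/2$ and $D=\max\{|x_i-x_{i'}|,r\}$.

If $W$ is a two-dimensional subspace containing $e_j$ and $e_{j'}$, then
\[
|e_j'\wedge e_{j'}'|\ge|Pe_j\wedge Pe_{j'}|=|e_j\wedge e_{j'}|\dist(n,W).
\]
As $t<d-2$, the function $\dist(n,W)^{-t}$ is integrable. So the expected $t$-energy of $(e'_j)$ is $\lesssim r^{-\e}$. Also $\PP(|Pe_j|<r^{5\e})\lesssim r^{10\e}$ for each $j$. Let $\Omega_0$ be the event that the energy exceeds $r^{-8\e}$ or that $q\{j:|Pe_j|<r^{5\e}\}>r^{2\e}$. Then $\PP(\Omega_0)\le r^{6\e}$.

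Take $\omega$ from Lemma \ref{lem:slice}. Restrict $G$ to $i\in I_\omega$ and $|Pe_j|\ge r^{5\e}$, which leaves $(p_\omega\times q)$-measure at least $r^{8\e}$. Within the slice, $P$ changes distances by at most $2r$. Hence the $(s-1)$-energy of $(x'_i)$ with respect to $p_\omega$ is $\lesssim r^{-5\e}$. Admissibility in $n^\perp$ gives a $j$ such that the numbers $e_j'\cdot x_i'$, with $(i,j)$ in the restricted $G$, have $r$-covering number at least $r^{-u}$. For these $i$,
\[
e_j\cdot x_i=|Pe_j|\,e_j'\cdot x_i'+(e_j\cdot n)a+O(r).
\]
So the numbers $e_j\cdot x_i$ have covering number $\gtrsim r^{5\e-u}$, which suffices.

(b) We slice the directions. Put $J_n=\{j:|e_j\cdot n|<r\}$. The probability that $j\in J_n$ is independent of $j$ and comparable to $r$. Write $e_{j'}=e_j\cos\alpha+f\sin\alpha$, where $f\perp e_j$ is a unit vector. If $j,j'\in J_n$, then $|e_j\cdot n|<r$ and $|f\cdot n||\sin\alpha|<2r$. Thus
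\[
\PP(j,j'\in J_n)\lesssim r^2/\max\{|e_j\wedge e_{j'}|,r\}.
\]
Since $|Pz|=|n\wedge z|$ and $s<d-1$, the expected $s$-energy of $(x'_i)$ is $\lesssim r^{-\e}$. Let $\Omega_0$ be the event that it exceeds $r^{-8\e}$, and apply Lemma \ref{lem:slice} with the roles of $I$ and $J$ exchanged.

For $j\in J_n$ we have $e_j'=e_j+O(r)$. So the $(t-1)$-energy of $(e'_j)$ on the chosen slice is $\lesssim r^{-5\e}$, and $e_j\cdot x_i=e'_j\cdot x'_i+O(r)$. Admissibility in $n^\perp$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
We induct on $d$, starting from Lemma \ref{lem:plane}. Since $\Phi_d$ is left-continuous in $t$, we may assume that $t$ is not an integer.

If $t<d-2$, then $\Phi_d(s,t)>0$ forces $s>1$. As $\Phi_d(s,t)=\Phi_{d-1}(s-1,t)$, Lemma \ref{lem:induct}(a) applies.

If $t>d-2$, then $\Phi_d(s',t)=1$ for $s'$ slightly below $d-1$, so we may assume that $s<d-1$. As $\Phi_d(s,t)=\Phi_{d-1}(s,t-1)$, Lemma \ref{lem:induct}(b) applies.
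\end{proof}

\section{Distance set estimates}\label{sec:dist}

\subsection{Measures that charge planes}

\begin{lemma}\label{lem:alt}
Let $1\le k\le d-1$ be an integer and $k-1<\sigma<t\le k$, and let $\mu,\nu$ be $t$-Frostman measures on $\R^d$. After passing to normalized restrictions to disjoint compact sets, either $(\mu,\nu)$ has $\sigma$-thin tubes, or both measures are supported in one affine $k$-plane.
\end{lemma}

\begin{proof}
The measures have no atoms, so we may assume that their supports are disjoint. If some $k$-plane has positive mass for both, we restrict to it. If all $k$-planes are null for both, we use Theorem \ref{thm:Ren}. In the remaining case we may assume that one measure is supported in a $k$-plane $W$, and the other at distance at least $c>0$ from $W$. Fix a ball $B$ containing both supports.

Let $\ell$ be a line through a point $z\in B$ with $\dist(z,W)\ge c$. We claim that
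\begin{equation}\label{eq:transv}
\operatorname{diam}\{w\in W\cap B:\dist(w,\ell)\le\lambda\}\lesssim\lambda.
\end{equation}
We may assume $\lambda<c/2$. Let $l_1\ne l_2$ be points of $\ell$ within $\lambda$ of $W\cap B$. Writing $z$ as an affine combination of them gives $c\le\lambda+2\lambda|z-l_1|/|l_1-l_2|$. Hence $|l_1-l_2|\lesssim\lambda$, as claimed.

If $\nu$ is supported in $W$, then \eqref{eq:transv} gives \eqref{eq:thin} directly, with $G=\supp\mu\times\supp\nu$.

Suppose that $\mu$ is supported in $W$, and let $y\ne y'$ lie in $\supp\nu$. If $x\in\supp\mu$ and $|\pi(x,y)\wedge\pi(x,y')|\le\rho$, then $x$ is within $O(\rho/|y-y'|)$ of the line through $y$ and $y'$. By \eqref{eq:transv}, such $x$ have $\mu$-measure $\lesssim(\rho/|y-y'|)^t$. Since $\sigma<t$,
\[
\iiint\frac{d\mu(x)\,d\nu(y)\,d\nu(y')}{|\pi(x,y)\wedge\pi(x,y')|^{\sigma}}\lesssim\iint\frac{d\nu(y)\,d\nu(y')}{|y-y'|^{\sigma}}<\infty.
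\]
Let $G$ consist of the pairs $(x,y)$ for which the integral in $y'$ is at most $K$. For large $K$ this set has positive measure, and it satisfies \eqref{eq:thin} with the bound $K(2\rho)^\sigma$.
\end{proof}

\subsection{From linear projections to distances}

\begin{prop}\label{prop:dist}
Let $(d,s,\sigma,u)$ be admissible and $0<v<u$. There is $\e>0$ with the following property. Suppose that $(\mu,\nu)$ has $\sigma$-thin tubes in $\R^d$, that $\mu$ is $(s-\e)$-Frostman, and that
\begin{equation}\label{eq:box}
|\supp\mu|_{2^{-a}}\lesssim2^{(s+\e)a}\qquad(a\in\cA).
\end{equation}
Here $\cA\subset\N$ is a nonempty set that meets $(a,2a]$ for each $a\in\cA$. Then $\hdim\Delta^y(\supp\mu)\ge v$ for some $y\in\supp\nu$.
\end{prop}

\begin{proof}
Fix $w\in(v,u)$, and let $\e_0$ be the constant from Definition \ref{def:adm}. Put $\gamma=(w-v)/5$ and $\e=\gamma\e_0/10$. Let $G$ be as in \eqref{eq:thin}. We ignore dyadic cubes of zero $\mu$-measure, and fix a point $x_Q\in Q\cap\supp\mu$ in each of the others.

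\emph{Step 1: crowded cubes.} A \emph{window} is a pair of integers $(a,b)$ with $a\in\cA$ and $(1+\gamma)a\le b\le2a$. Given a window, set $r=2^{a-b}$. Then $r\ge 2^{-a}$ and $r^{-\e_0}\ge2^{10\e a}$. A cube $Q'\in\cD_b$, contained in $Q\in\cD_a$, is \emph{crowded for $y$} in this window if
\[
\mu\big\{x\in Q:|\Delta^y(x)-\Delta^y(x_{Q'})|\le(1+\sqrt d)2^{-b}\big\}>r^w\mu(Q).
\]
We claim that, for large $a$,
\begin{equation}\label{eq:crowded}
(\mu\times\nu)\{(x,y)\in G:\cD_b(x)\text{ is crowded for }y\}\lesssim2^{-\e a}.
\end{equation}

By \eqref{eq:box}, the cubes $Q\in\cD_a$ with $\mu(Q)<2^{-(s+2\e)a}$ have total mass $\lesssim2^{-\e a}$. Fix any other $Q$, and let
\[
Y_Q=\big\{y:\mu_Q\{x:(x,y)\in G\}\ge2^{-\e a}\big\}.
\]
The pairs in $G$ with $x\in Q$ and $y\notin Y_Q$ have mass at most $2^{-\e a}\mu(Q)$. So do the pairs with $y\in Y_Q$, unless $\nu(Y_Q)\ge2^{-\e a}$, which we now assume.

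Consider the probability spaces $(Q,\mu_Q)$ and $(Y_Q,\nu_{Y_Q})$, with points and directions
\[
\tilde x=2^ad^{-1/2}(x_{\cD_b(x)}-x_Q)\in B^d,\qquad e_y=\pi(x_Q,y).
\]
For $\rho\ge r$, the Frostman condition gives
\[
\mu_Q\{x:\tilde x\in B_\rho\}\lesssim2^{3\e a}\rho^{s-\e}\le2^{4\e a}\rho^s.
\]
For $x\in Q$ we have $|\pi(x,y)-e_y|\lesssim2^{-a}\le\rho$. Averaging \eqref{eq:thin} over $x$ with respect to $\mu_Q$ therefore gives
\[
\nu_{Y_Q}\{y:|e_y\wedge e|\le\rho\}\lesssim2^{2\e a}\rho^\sigma.
\]
Hence the $s$-energy of the points and the $\sigma$-energy of the directions are $\lesssim a2^{4\e a}$, and so at most $r^{-\e_0}$.

Now fix $y$. By the definition of crowding, the values $\Delta^y(x_{Q'})$ for crowded $Q'\subset Q$ have $2^{-b}$-covering number $O(r^{-w})$. Since $b\le2a$ and the supports are separated,
\[
\Delta^y(x_{Q'})=\Delta^y(x_Q)+e_y\cdot(x_{Q'}-x_Q)+O(2^{-b}).
\]
So the values $e_y\cdot\tilde x$, for $x$ in crowded cubes, have $r$-covering number $O(r^{-w})$, which is less than $r^{-u}$. By admissibility, the crowded pairs have $(\mu_Q\times\nu_{Y_Q})$-measure less than $r^{\e_0}\le2^{-\e a}$. Summing over $Q$ proves \eqref{eq:crowded}.

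\emph{Step 2: iteration.} There are at most $a$ windows for each $a$, so the bounds \eqref{eq:crowded} are summable. By Fubini, there are $a_0\in\cA$, $y\in\supp\nu$ and a Borel set $Z\subset\supp\mu$ with $\mu(Z)>0$, such that no cube meeting $Z$ is crowded for $y$ in any window with $a\ge a_0$. Define
\[
M_b=\sup_L\ \sum\{\mu(Q'):Q'\in\cD_b,\ Q'\cap Z\ne\varnothing,\ \Delta^y(x_{Q'})\in L\},
\]
where $L$ ranges over intervals of length $2^{-b}$. For $a\in\cA$ with $a\ge a_0$, and $a<b\le2a$, we claim that
\begin{equation}\label{eq:rec}
M_b\le C\,2^{-w(b-a)+\gamma a}M_a.
\end{equation}
Indeed, group the cubes in the sum according to the cube $Q\in\cD_a$ containing them. These $Q$ meet $Z$ and satisfy $\dist(\Delta^y(x_Q),L)\le\sqrt d\,2^{-a}$, so their total mass is $\lesssim M_a$. This proves \eqref{eq:rec} if $b<(1+\gamma)a$. Otherwise $(a,b)$ is a window. Each group then contains an uncrowded cube, and so has mass at most $2^{-w(b-a)}\mu(Q)$. This again gives \eqref{eq:rec}.

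Let $a_{i+1}=\max(\cA\cap(a_i,2a_i])$, so that $a_{i+2}>2a_i$. If $a_m<T\le a_{m+1}$, then $m\lesssim\log T$ and $a_0+\dots+a_m\le4T$. Applying \eqref{eq:rec} along $a_0,\dots,a_m,T$ gives
\[
M_T\le C^{m+1}2^{-w(T-a_0)+4\gamma T}\lesssim2^{-vT}.
\]
The image of $\mu|_Z$ under $\Delta^y$ gives mass $\lesssim M_T$ to every interval of length $2^{-T}$. The mass distribution principle completes the proof.
\end{proof}

\subsection{Proofs of the lower bounds}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $u\ge0$. If $t>d-1$ then $\Phi_d(s,d-1)=1$, so we may also assume $t\le d-1$. Let $k=\lceil t\rceil$, and choose
\[
k-1<\sigma<t'<t,\qquad u<v<v'<\Phi_d(s,\sigma).
\]
By Theorem \ref{thm:proj}, $(d,s,\sigma,v')$ is admissible. If $k\ge2$, then $s>1$ and $\Phi_k(\min\{s,k\},k-1)=1$. In that case we also fix $\sigma'\in(k-2,k-1)$ such that $(k,s,\sigma',v')$ is admissible.

Take $\e$ small enough for Proposition \ref{prop:dist} to apply to these tuples and $v$. We also require $s-\e>\max\{t',u\}$, which is possible because $\Phi_d(s,t)\le s$.

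There is an $(s-\e)$-Frostman measure supported in $X$. Since $\pdim X=s$, the set $X$ is covered by countably many closed sets of upper box dimension less than $s+\e$. Restricting to one of them, we get an $(s-\e)$-Frostman measure $\mu$ with $X_0=\supp\mu\subset X$ that satisfies \eqref{eq:box} with $\cA=\N$. Both properties pass to further restrictions.

The exceptional set in the theorem is contained in
\[
E=\{y:\hdim\Delta^y(X_0)\le u\}=\bigcap_n\{y:\cH_\infty^{u+1/n}(\Delta^y(X_0))<1/n\}.
\]
The sets on the right are open because $X_0$ is compact, so $E$ is Borel. Suppose that $\hdim E>t'$. Take a $t'$-Frostman measure $\nu$ supported in $E$, and apply Lemma \ref{lem:alt} with exponents $\sigma<t'$.

If we obtain $\sigma$-thin tubes, Proposition \ref{prop:dist} gives $y\in E$ with $\hdim\Delta^y(X_0)\ge v$, a contradiction.

Otherwise both measures lie in a $k$-plane, which we identify with $\R^k$. If $k=1$, every $y\in\supp\nu$ has $\hdim\Delta^y(X_0)\ge s-\e>u$, again a contradiction. If $k\ge2$, both measures vanish on $(k-1)$-planes, since $t'>k-1$. Theorem \ref{thm:Ren} in $\R^k$, with Frostman exponent $k-1$, gives $\sigma'$-thin tubes. Proposition \ref{prop:dist} in $\R^k$ then gives the same contradiction. Hence $\hdim E\le t'<t$.
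\end{proof}

Theorems \ref{thm:even}(i) and \ref{thm:odd}(i) follow by taking $Y=X$ and evaluating $\Phi_d(s,s)$.

\begin{proof}[Proof of Corollary \ref{cor:exc}]
Let $t_0$ be the claimed bound, and note that $t_0\le d-s\le s$. For $t>0$, the inequality $\Phi_d(s,t)\ge u$ holds exactly when
\[
t\ge d-s-2+2u\quad\text{and}\quad t>\lceil d-s+u\rceil-2.
\]
For any such $t\le s$, Theorem \ref{thm:main}, applied along a sequence $u_n\uparrow u$, bounds the dimension of the exceptional set by $t$. If $t_0<s$, let $t\downarrow t_0$. If $t_0=s$, take $t=s$, for which $\Phi_d(s,s)=1$.

Conversely, if $0<t<t_0$ then $\Phi_d(s,t)<u$. Theorem \ref{thm:sharp}, proved below, then gives an exceptional set of dimension at least $t$.
\end{proof}

\section{Examples defined by digits}\label{sec:digits}

\subsection{Digit sets}

For $P\subset\N$, let
\[
K(P)=\Big\{\sum_{n\in P}\omega_n2^{-n}:\omega_n\in\{0,1\}\Big\}.
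\]
The Hausdorff dimension of $K(P)^m$ is $m$ times the lower density of $P$. Its packing and upper box dimensions are $m$ times the upper density; see \cite[Chapters 1--2]{BP}. In particular, compact regular sets of every dimension exist. For $\ell\in\N$, put
\[
\Pi(\ell,\alpha)=\{n\in\N:(n\bmod\ell)<\alpha\ell\},
\]
with residues in $\{0,\dots,\ell-1\}$. Then $\Pi(\ell,\alpha)+\Pi(\ell,\beta)\subset\Pi(\ell,\alpha+\beta)$.

Below, $L$ runs through the sequence $L_1=4$, $L_{i+1}=L_i^4$. We specify digit sets on each block $(L,L^4]$, and use no digits in $[1,4]$. The next lemma controls carries.

\begin{lemma}\label{lem:carry}
Let $M,T\in\N$, and let $F\subset\{1,\dots,T\}$ be a union of $m$ intervals of integers. Let $S$ consist of the sums $\sum_{n\ge1}c_n2^{-n}$, where $c_n\in\mathbb Z$, $|c_n|\le Mn$, and $c_n=0$ for $n\in[1,T]\setminus F$. Then
\[
|S|_{2^{-T}}\le(6MT)^{m+1}2^{|F|}.
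\]
\end{lemma}

\begin{proof}
We may take the intervals disjoint. The sum over one of them, $[n_1,n_2]$, is an integer multiple of $2^{-n_2}$ of modulus at most $2MT2^{-n_1}$. So it takes at most $6MT\,2^{n_2-n_1}$ values. The sum over $n>T$ has modulus at most $3MT2^{-T}$.
\end{proof}

We apply the lemma to squared distances. This suffices, because squaring preserves the Hausdorff dimension of subsets of $[0,\infty)$, and Hausdorff dimension is at most lower box dimension.

\subsection{Proof of Theorem \ref{thm:sharp}}

We may assume $\Phi_d(s,t)<1$, so that $k=\lceil t\rceil\le d-1$. Put $\sigma=t-k+1\in(0,1]$ and $\tau=s+k+1-d$. Then
\[
\Phi_d(s,t)=\max\{0,\min\{\tau,(\tau+\sigma)/2\}\}.
\]

Let $R\subset\N$ agree with $\Pi(L^2,\sigma)$ on each block $(L,L^4]$. Its density in $[1,L]$ tends to $\sigma$. It contains all integers in $(L,\sigma L^2)$, and $|R\cap[1,n]|\ge\sigma n-L-1$ for $\sigma L^2\le n\le L^4$. So its lower density is $\sigma$. In $\R^d=\R^{k-1}\times\R\times\R^{d-k}$, define
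\[
Y=[0,1]^{k-1}\times K(R)\times\{0\}.
\]
Then $\hdim Y=t$.

If $\tau\le0$, then $s\le d-k-1$. Take for $X$ a compact $s$-regular subset of the unit sphere of $\{0\}\times\{0\}\times\R^{d-k}$. Each $\Delta^y(X)$ with $y\in Y$ is a single point.

If $\tau>0$, we choose compact regular sets $A,C\subset[0,1]$ whose dimensions add up to $\tau$, and put
\[
X=\{(0,-a/2,z):a\in A,\ a^2/4+|z|^2\in1+C\}.
\]
This is a bi-Lipschitz image of $A\times C\times S^{d-k-1}$, so it is $s$-regular. For $y=(y',b,0)\in Y$, the squared distances from $y$ to $X$ form the set
\[
1+|y|^2+C+bA.
\]
If $\tau\le\sigma$, the choice $A=\{0\}$ finishes the proof.

Suppose that $\tau>\sigma$, and let $\alpha=(\tau-\sigma)/2$. Then $\alpha+\sigma=\Phi_d(s,t)<1$. For $0<\beta<1$, let $P_\beta$ agree with $\Pi(\sqrt L,\beta)$ on $(L,L^3]$ and with $\Pi(L^2,\beta)$ on $(L^3,L^4]$. The period in use at position $n$ tends to infinity and is $o(n)$, so $P_\beta$ has density $\beta$. Take $A=K(P_\alpha)$ and $C=K(P_{\alpha+\sigma})$.

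Fix $b\in K(R)$, and let $T=L^4$ with $\sigma L>1$. Then $R\cap[1,T]\subset\Pi(L^2,\sigma)$. Split $a\in A$ and $c\in C$ as $a'+a''$ and $c'+c''$, where $a'$ and $c'$ carry the first $L^3$ digits. There are at most $4^{L^3}$ values of $c'+ba'$. The numbers $c''+ba''$ are of the form in Lemma \ref{lem:carry}, with
\[
M=1,\qquad F=\Pi(L^2,\alpha+\sigma)\cap[1,T],\qquad m\le L^2+1.
\]
Therefore $|C+bA|_{2^{-T}}\le2^{(\alpha+\sigma+o(1))T}$, as required.\qed

\subsection{Proof of Theorem \ref{thm:threshold}}

Here a single regular digit set has to be added to itself, and its early digits do not fit the later periodic pattern. We insert long gaps, inside which the early digits cause no harm.

Let $p=s/d$, $\eta=1-\sqrt{2p}$ and $q=(1-\eta)/2$, so that $q(1-\eta)=p<q$. Let $P$ agree with
\[
\Pi(\sqrt L,p)\ \text{ on }(L,L^3],\qquad \Pi(\sqrt L,q)\cap\Pi(L^2,1-\eta)\ \text{ on }(L^3,L^4].
\]
Then $P$ has density $p$, so $X=K(P)^d$ is $s$-regular.

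Let $T=L^4$, and suppose that $n\in P+P$ and $L^3+L<n\le T$. If both summands exceed $L$, then $n\in\Pi(\sqrt L,2q)$. Otherwise one summand is at most $L$ and the other exceeds $L^3$, so $n\in\Pi(L^2,1-\eta+1/L)$. Thus $(P+P)\cap[1,T]$ lies in
\[
F=[1,T]\cap\Big([1,L^3+L]\cup\Pi(\sqrt L,1-\eta)\cup\Pi(L^2,1-\eta+1/L)\Big).
\]
This is a union of $O(T/\sqrt L)$ intervals of integers, and $|F|=(1-\eta^2+o(1))T$.

Every squared distance in $X$ has the form $\sum_{n\in P+P}c_n2^{-n}$ with integers $|c_n|\le dn$. Since $\log T=o(\sqrt L)$, Lemma \ref{lem:carry} gives $\hdim\Delta(X)\le1-\eta^2$.\qed

\section{Examples built from spheres}\label{sec:spheres}

\subsection{The common construction}

Let $m=\lfloor d/2\rfloor$ and $0<s\le m$. Fix $c=c(d)\in(0,1/80)$ with the following property.
\begin{itemize}
\item[($*$)] Let $0\le k\le m$ and $0<r'\le r$. If $S$ is a $k$-plane, or a $k$-sphere of radius at least $r$, and $z\in S$, then $S\cap B(z,r/20)$ contains an $r'$-separated set of at least $c(r/r')^k$ points.
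\end{itemize}
For a large integer $N$, we use one of two choices of parameters:
\begin{enumerate}[(I)]
\item $N_n=N$ and $b_n=N^{1/s}$, allowed only if $s<m$;
\item $N_n=N+n$ and $b_n=c^{-2}N_n^{1/s}$.
\end{enumerate}
In both cases $b_n\ge10$ and $N_n\le c^2b_n^m$. Put $r_0=1$ and $r_n=(b_1\cdots b_n)^{-1}$.

Starting with $Z_0=\{0\}$, we give each $z\in Z_{n-1}$ exactly $N_n$ children. They lie in $B(z,r_{n-1}/10)$ and are $r_n$-separated, and all the children together form $Z_n$. By ($*$), the children of $z$ can be placed in any given $m$-plane through $z$, or on any given $m$-sphere through $z$ of radius at least $r_{n-1}$.

Let $X$ be the compact set of limits along branches, and $X_z$ the part descending from $z\in Z_n$. All descendants of $z$, and hence $X_z$, lie within $r_n/9$ of $z$. So the sets $X_z$, $z\in Z_n$, are $(7r_n/9)$-separated. The natural measure gives each of them mass $(N_1\cdots N_n)^{-1}$. In case (I) this mass is $r_n^s$, and $X$ is Ahlfors $s$-regular. In case (II) it is $r_n^{s+o(1)}$ and $\log r_{n+1}/\log r_n\to1$, so $X$ is $s$-regular. This holds however the children are placed.

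Call $(w,w')\in Z_g\times Z_g$ a \emph{distant pair} if $|w-w'|\ge100r_g$. The countably many products $X_w\times X_{w'}$ over distant pairs cover all pairs of distinct points of $X$.

Label the vertices of the tree by words. Fix a list in which every ordered pair of words of equal length occurs infinitely often. The construction proceeds in rounds. In round $i$ we first add one generation arbitrarily. If the $i$th pair on the list has already been placed and is distant, we then \emph{treat} it by adding finitely many generations, as described below. Thus every distant pair is treated infinitely often. Children whose position is not specified are placed arbitrarily.

\subsection{Proof of Theorem \ref{thm:even}(ii) and (iii)}

Here $d=2m$ and $s<m$. Set
\[
D_n=\Big\lceil\frac{N_n}{cb_n^{m-1}}\Big\rceil,\qquad\beta=\limsup_{n\to\infty}\frac{\log(2D_n-1)}{\log b_n}.
\]
Then $D_n-1\le cb_n$ and $D_n\le1+c^{-1}b_n^{s-m+1}$. In case (II) this gives $\beta\le\theta$. In case (I) it gives $\beta\le\theta+O(1/\log N)$. If moreover $s<m-1$ and $N$ is large, then $D_n=1$ and $\beta=0$. In view of part (i), it suffices to arrange that $\hdim\Delta(X)\le\beta$.

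Suppose that round $i$ treats $(w,w')$, and that $Z_{n_0}$ is the last generation built so far. Let $\rho=|w-w'|$. Choose an $m$-dimensional subspace $V$ such that the projections of $w-w'$ onto $V$ and $V^\perp$ both have length $\rho/\sqrt2$. Throughout the treatment, a descendant $z$ of $w$ gets its children in $z+V$, and a descendant $z'$ of $w'$ gets its children in $z'+V^\perp$.

We handle in turn the finitely many pairs $(q,q')\in Z_{n_0}^2$ with $q$ descending from $w$ and $q'$ from $w'$. Let $o$ be the point where $q+V$ meets $q'+V^\perp$. For all descendants $z$ of $q$ and $z'$ of $q'$ created in this round,
\begin{equation}\label{eq:Lenz}
|z-z'|^2=|z-o|^2+|z'-o|^2.
\end{equation}
Since $z-o$ is the projection of $z-q'$ onto $V$, we have $\rho/2\le|z-o|\le\rho$. The same holds for $z'$.

Suppose that the turn of $(q,q')$ begins after generation $n_1$. For $n_1<n\le n_2$, place the children of each descendant $z\in Z_{n-1}$ of $q$ on the $(m-1)$-spheres
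\[
\{x\in o+V:|x-o|^2=|z-o|^2+4\rho r_nk\},\qquad0\le k<D_n.
\]
Their radii exceed $|z-o|$ by at most $4r_n(D_n-1)\le r_{n-1}/20$. In particular the radii are at most $2\rho$, and so consecutive ones differ by at least $r_n$. By ($*$), the spheres offer at least $cb_n^{m-1}D_n\ge N_n$ suitable positions. Do the same for the descendants of $q'$, with $V^\perp$ in place of $V$.

Let $z,z'\in Z_{n_2}$ descend from $q,q'$, and let $z_1,z_1'$ be their ancestors in $Z_{n_1}$. By \eqref{eq:Lenz},
\[
|z-z'|^2=|z_1-z_1'|^2+4\rho\sum_{n_1<n\le n_2}k_nr_n,\qquad k_n\in\{0,\dots,2D_n-2\}.
\]
So, whatever is done later, the distances between $X_q$ and $X_{q'}$ are covered by
\[
|Z_{n_1}|^2\prod_{n_1<n\le n_2}(2D_n-1)
\]
intervals of length $r_{n_2}$. This number times $r_{n_2}^{\beta+1/i}$ tends to $0$ as $n_2\to\infty$. Choose $n_2$ so that the product is less than $1/(i|Z_{n_0}|^2)$, and pass to the next pair $(q,q')$.

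At the end of the round, the distances between $X_w$ and $X_{w'}$ are covered by intervals $U$ with $\sum|U|^{\beta+1/i}\le1/i$. This happens for infinitely many $i$, so these distances form a set of dimension at most $\beta$. Taking the union over distant pairs gives $\hdim\Delta(X)\le\beta$.\qed

\subsection{Proof of Theorem \ref{thm:odd}(ii)}

Here $d=2m+1$. To treat $(w,w')$ in round $i$, starting from generation $n_0$, choose an $m$-dimensional subspace $V$ orthogonal to $w-w'$. Throughout the treatment, a descendant $z$ of $w$ gets its children in $z+V$.

We handle in turn the descendants $q\in Z_{n_0}$ of $w$. Suppose that the turn of $q$ begins after generation $n_1$. For $n_1<n\le n_2$, place the children of each descendant $z'\in Z_{n-1}$ of $w'$ on
\[
\{x\in z'+V^\perp:\dist(x,q+V)=\dist(z',q+V)\}.
\]
This is an $m$-sphere through $z'$ of radius at least $|w-w'|/2$, and each point of $q+V$ is equidistant from all its points. So each point of $q+V$ has at most $|Z_{n_1}|$ distances to the descendants of $w'$ in $Z_{n_2}$.

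Every $y\in X_q$ is within $r_{n_2}/9$ of its ancestor in $Z_{n_2}$, which lies in $q+V$. Hence $\Delta^y(X_{w'})$ is covered by $|Z_{n_1}|$ intervals of length $r_{n_2}$. Choose $n_2$ so that $|Z_{n_1}|r_{n_2}^{1/i}\le1/i$, and pass to the next $q$.

After the round, $\cH_\infty^{1/i}(\Delta^y(X_{w'}))\le1/i$ for all $y\in X_w$. This happens for infinitely many $i$, so $\hdim\Delta^y(X_{w'})=0$. For each $y\in X$, the set $X\setminus\{y\}$ is a countable union of sets $X_{w'}$ with $(w,w')$ distant and $y\in X_w$. Therefore $\hdim\Delta^y(X)=0$.\qed

\section{Extensions and remarks}\label{sec:ext}

\subsection{Regularity along a sparse sequence of scales}

As in \cite{KS}, linearization is valid between the scales $\delta$ and $\delta^2$. Regularity is therefore needed only once in each such range.

\begin{theorem}\label{thm:sparse}
Theorem \ref{thm:main} remains true if $X$ is a bounded Borel set with $\hdim X=s$ for which there is a sequence $\delta_n\downarrow0$ with
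\[
\delta_{n+1}\ge\delta_n^2,\qquad|X|_{\delta_n}\le\delta_n^{-s-o(1)}.
\]
\end{theorem}

\begin{proof}
Packing dimension was used only to obtain \eqref{eq:box}. That estimate now holds for every measure supported in $X$, with $\cA=\{\lceil\log_2(1/\delta_n)\rceil:n\ge n_0\}$ and $n_0$ large.
\end{proof}

Such sets can be far from regular. For example, let $P=\N\cap\bigcup_n(2^n,(1+s/d)2^n]$. Then $K(P)^d$ satisfies the hypothesis and has packing dimension $2sd/(s+d)$, which is $2d/3$ when $s=d/2$.

\subsection{Remaining questions}

We do not know whether Theorem \ref{thm:main} holds for all Borel sets with $\hdim X=s$. The case $s=t=d/2$ would give the dimension version of the pinned Falconer conjecture in every dimension. Theorems \ref{thm:sharp} and \ref{thm:even} show that no better bound is possible.

For odd $d$ and $(d-1)/2<s<d/2$, Theorems \ref{thm:odd} and \ref{thm:threshold} place the infimum of $\sup_{y\in X}\hdim\Delta^y(X)$ over $s$-regular sets between $s-d/2+1$ and $1-(1-\sqrt{2s/d})^2$. In this range the set of pins in our proof of Theorem \ref{thm:sharp} is not regular, and we do not know whether the lower bound is attained with $Y=X$.

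\end{document}
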